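\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmmain}{Theorem~\ref{main}}
\newtheorem*{thmcrit}{Theorem~\ref{crit}}
\newtheorem*{thmpar}{Theorem~\ref{param}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\epsilon}
\newcommand{\Lie}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\Pa}[1]{P_{\mathrm{#1}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SL}{SL}

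\title[The Galois groupoid of the Painlev\'e equations]{The Galois groupoid of the Painlev\'e equations\\ for all values of the parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Malgrange's conjecture on the Painlev\'e equations for all values of the parameters: apart from the classically solvable cases, the Galois groupoid is the full volume-preserving pseudogroup. The same holds when the parameters are treated as variables, along any subvariety of the normalised parameter space. The proof specialises differential invariants at the irregular singular point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nonlinear Galois theory and the Painlev\'e equations}

Painlev\'e expected the irreducibility of his equations to be explained by a Galois theory, and J.~Drach tried to compute the corresponding group \cite{Drach}. Rigorous foundations came much later, with H.~Umemura \cite{Umemura} and B.~Malgrange \cite{Malgrange}. Malgrange's Galois groupoid of a vector field is the Zariski closure of its flow in the space of formal diffeomorphisms. It records all the rational geometric structures that the flow preserves.

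The six Painlev\'e equations are
\[
\begin{array}{ll}
\Pa{I}& u''=6u^2+x,\\[2pt]
\Pa{II}(\alpha)& u''=2u^3+xu+\alpha,\\[2pt]
\Pa{III}(\alpha,\beta,\gamma,\delta)& u''=\frac{u'^2}{u}-\frac{u'}{x}+\frac{\alpha u^2+\beta}{x}+\gamma u^3+\frac{\delta}{u},\\[3pt]
\Pa{IV}(\alpha,\beta)& u''=\frac{u'^2}{2u}+\frac32u^3+4xu^2+2(x^2-\alpha)u+\frac{\beta}{u},\\[3pt]
\Pa{V}(\alpha,\beta,\gamma,\delta)& u''=\big(\frac1{2u}+\frac1{u-1}\big)u'^2-\frac{u'}{x}+\frac{(u-1)^2}{x^2}\big(\alpha u+\frac\beta u\big)+\gamma\frac ux+\delta\frac{u(u+1)}{u-1},\\[3pt]
\Pa{VI}(\alpha,\beta,\gamma,\delta)& u''=\frac12\big(\frac1u+\frac1{u-1}+\frac1{u-x}\big)u'^2-\big(\frac1x+\frac1{x-1}+\frac1{u-x}\big)u'\\[3pt]
&\qquad+\frac{u(u-1)(u-x)}{x^2(x-1)^2}\big(\alpha+\beta\frac{x}{u^2}+\gamma\frac{x-1}{(u-1)^2}+\delta\frac{x(x-1)}{(u-x)^2}\big).
\end{array}
\]
Each of them preserves a rational volume form. Malgrange conjectured that there is no further invariant structure; see \cite{CL}.

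G.~Casale proved this for $\Pa{I}$ \cite{CasaleP1}. S.~Cantat and F.~Loray proved it for $\Pa{VI}$, except at the Picard parameters, where it fails \cite{CL,Casale6}. Their method rests on the nonlinear monodromy. Its extension to equations with an irregular singular point depends on a conjecture about wild monodromy \cite{PR}. Casale and J.-A.~Weil treated $\Pa{II}(0)$ and some special cases of $\Pa{III}$ by linearising along an algebraic solution \cite{CW}.

Casale and D.~Davy then proved a semicontinuity theorem for Galois groupoids in families \cite{CD}. They deduced the conjecture for all six families when the parameters are \emph{general}, that is, outside a countable union of proper subvarieties. That union is not determined by their proof. Nor can it be made finite in their semicontinuity theorem, since the Picard parameters are Zariski dense. The purpose of this article is to determine it exactly.

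\subsection{The results}

Take first the second equation. Its vector field is
\[
X=\frac{\partial}{\partial x}+v\frac{\partial}{\partial u}+(2u^3+xu+\alpha)\frac{\partial}{\partial v},
\]
and it preserves the area form $\omega=du\wedge dv$ on the fibres of $x$. Hence $\Gal(X)$ is contained in
\[
\Vol(X)=\{\phi\mid \phi^*dx=dx,\ \phi^*X=X,\ \phi^*(dx\wedge\omega)=dx\wedge\omega\}.
\]
We shall see that equality holds for every $\alpha\in\C$. The pseudogroup $\Vol(P_J)$ is defined in the same way for each $J$, where $\omega/(du\wedge dv)$ is respectively
\[
1,\qquad 1,\qquad \frac{x}{u^2},\qquad \frac1u,\qquad \frac{x}{u(u-1)^2},\qquad \frac{x(x-1)}{u(u-1)(u-x)}.
\]
Call a Painlev\'e equation \emph{exceptional} if it is one of the following.
\begin{enumerate}
\item[(E1)] $\Pa{III}$ with $\alpha=\gamma=0$ or $\beta=\delta=0$.
\item[(E2)] $\Pa{V}$ with $\gamma=\delta=0$.
\item[(E3)] $\Pa{VI}$ with Picard parameters: $(\alpha,\beta,\gamma,\delta)=\frac12(\theta_1^2,-\theta_2^2,\theta_3^2,1-\theta_4^2)$, where either $\theta\in(\frac12+\Z)^4$, or $\theta\in\Z^4$ and $\sum\theta_i$ is even.
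\end{enumerate}

\begin{thmmain}
Let $P$ be a Painlev\'e equation with arbitrary complex parameters. If $P$ is not exceptional, then $\Gal(P)=\Vol(P)$. If $P$ is exceptional, then $\Gal(P)$ is finite dimensional.
\end{thmmain}

The new cases are $\Pa{II}$, $\Pa{III}$, $\Pa{IV}$ and $\Pa{V}$. For $\Pa{VI}$ we quote \cite{CL,Casale6}. Instead of specialising the parameters, we keep them fixed and let $x$ tend to infinity. In Boutroux's variables \cite{Boutroux} the first five equations take the form
\begin{equation}\label{E}
\frac{d^2q}{dz^2}+\frac1z\frac{dq}{dz}+\frac{\partial V}{\partial q}=0,\qquad V=V_0(w)+\frac{V_1(w)}{z}+\cdots\in\C(w,1/z),
\end{equation}
where $w=q$ or $w=e^q$. We prove a result for all such equations.

\begin{thmcrit}
Assume that
\begin{enumerate}
\item[(H1)] either $w=q$ and $V_0$ is a polynomial of degree at least $3$, or $w=e^q$ and $V_0$ is a Laurent polynomial with poles at both $0$ and $\infty$;
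\item[(H2)] $V_0$ has a critical value $c$ such that, at every critical point $a$ with $V_0(a)=c$, one has $V_0''(a)\neq0$ and $V$ is regular at $(q,1/z)=(a,0)$.
\end{enumerate}
Then the vector field $X$ of \eqref{E} satisfies $\Gal(X)=\Vol(X)$.
\end{thmcrit}

The proof needs neither a particular solution nor the Painlev\'e property. An invariant line field would force the periods of the curves $p^2/2+V_0=h$ to have finite monodromy. An invariant connection, transported around the nodal curve $h=c$, would give a rational solution of a difference equation of trigamma type. A degeneration to an autonomous equation, namely $u''=6u^2$, was already the starting point of \cite{CasaleP1}.

The parameters can also be regarded as dependent variables. After removing the rescalings of $u$ and $x$, which give trivial deformations, one is led to the \emph{normalised families}
\[
\Pa{II}(\alpha),\ \ \Pa{III}(\alpha,\beta,1,-1),\ \ \Pa{III}(1,\beta,0,-1),\ \ \Pa{IV}(\alpha,\beta),\ \ \Pa{V}(\alpha,\beta,\gamma,-\tfrac12),\ \ \Pa{VI}(\alpha,\beta,\gamma,\delta).
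\]

\begin{thmpar}
Let $S$ be a smooth irreducible locally closed subvariety, of positive dimension, of the parameter space of a normalised family. Let $X$ be the Painlev\'e vector field on $\C^3\times S$. Then $\Gal(X)$ consists of all the formal transformations that fix the parameters and preserve $dx$, $X$ and the fibrewise area form.
\end{thmpar}

When $S$ is the whole parameter space of $\Pa{VI}$, this is due to D.~Bl\'azquez-Sanz, Casale and J.~S.~D\'iaz Arboleda \cite{BCD}.

\subsection{Organisation of the article}

Section~\ref{sec:frames} reduces the equality $\Gal=\Vol$ to the absence of three kinds of invariants. Section~\ref{sec:infty} excludes the first two for equation \eqref{E}. Section~\ref{sec:painleve} applies this to the Painlev\'e equations and then excludes the third kind, which concerns only the dependence on parameters.

\section{Frames and the Galois groupoid}\label{sec:frames}

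\subsection{Definitions}

Let $S$ be a smooth irreducible variety, possibly a point, and let $M$ be a dense Zariski open subset of $\C^3\times S$. Write $x$ for the first coordinate and $M_s$ for the fibre over $s\in S$. Let $X$ be a vector field on $M$, tangent to the $M_s$, with $Xx=1$. An object is \emph{vertical} if it is defined along the two-dimensional fibres of $M\to\C\times S$. The Lie derivative $\Lie_X$ acts on vertical objects, and \emph{invariant} means invariant under $X$. We assume given an invariant vertical area form $\omega$. We shrink $M$ so that $X$ and $\omega$ are regular and $\omega$ does not vanish.

Let $\Gal_k(X)$ be the Zariski closure of the set of $k$-jets of local flows of $X$ in the variety of invertible $k$-jets from $M$ to $M$. The \emph{Galois groupoid} is $\Gal(X)=\varprojlim\Gal_k(X)$. This agrees with Malgrange's definition \cite[\S3]{CD}. It is \emph{finite dimensional} if $\dim\Gal_k(X)$ is bounded. It is contained in the groupoid $\Vol(X)$ of formal transformations of $M$ over $S$ that preserve $dx$, $X$ and $\omega$.

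By a \emph{connection} we mean a vertical torsion-free connection for which $\omega$ is parallel. Connections form an affine space over the vertical cubic forms: we write $\nabla'=\nabla+C$ if
\[
C(Y_1,Y_2,Y_3)=\omega(\nabla'_{Y_1}Y_2-\nabla_{Y_1}Y_2,\,Y_3).
\]

Fix $s\in S$, put $L=\C(M_s)$, and let $\overline L$ be an algebraic closure of $L$. Consider the following conditions.
\begin{enumerate}
\item[(A)] No invariant vertical line field is defined over $\overline L$.
\item[(B)] No invariant connection is defined over $L$.
\item[(C)] No rational section $Z$ of $TM|_{M_s}$ with $dx(Z)=0$ and $[X,Z]=0$ projects to a nonzero vector of $T_sS$.
\end{enumerate}

\begin{remark}\label{change}
Condition (A) implies that every first integral in $\overline L$ is constant, since otherwise the kernel of its vertical differential would be an invariant line field. In particular $\omega$ is unique up to a scalar. In (B) one may replace $L$ by $\overline L$, because the average of the Galois conjugates of a connection is a connection. Finally, $\Lie_{f(x)X}=f(x)\Lie_X$ on vertical objects. So the conjunction of (A) and (B) is unaffected by algebraic changes of variables in which the new independent variable is a function of $x$ alone.
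\end{remark}

\subsection{A maximality criterion}

Let $R_k\to M_s$ be the bundle of $k$-jets at $(0,s)$ of maps $r$ from $\C^2\times S$ to a level set of $x$ in $M$, which commute with the projections to $S$ and satisfy $r^*\omega=dy_1\wedge dy_2$. It is a principal bundle under the group $\Gamma_k$ of $k$-jets of those transformations of $(\C^2\times S,(0,s))$ over $S$ that preserve $dy_1\wedge dy_2$. The field $X$ lifts to a $\Gamma_k$-invariant vector field on $R_k$.

When $S$ is a point, the next statement is a form of Casale's trichotomy \cite{CasaleP1,CW}, which rests on Cartan's classification. A version with parameters, based on the Kiso--Morimoto theorem, is used in \cite{BCD}. We give a direct proof.

\begin{proposition}\label{max}
If {\rm(A), (B), (C)} hold at $s$, then every trajectory in $R_k$ that lies over a Zariski dense trajectory of $M_s$ is Zariski dense. If they hold on a Zariski dense subset of $S$, then $\Gal(X)=\Vol(X)$. Conversely, if $S$ is a point and $\Gal(X)=\Vol(X)$, then {\rm(A)} and {\rm(B)} hold.
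\end{proposition}

\begin{proof}
We may take $k\ge2$. The differential field $(L,X)$ has constants $\C$. By Picard--Vessiot theory \cite[Ch.~1]{PS}, a minimal nonempty invariant closed subset of the generic fibre of $R_k$ is a torsor under an algebraic subgroup $G\subset\Gamma_k$. Thus a $G$-fixed point in a $\Gamma_k$-variety gives an invariant rational section of the associated bundle. We show that $G=\Gamma_k$, which proves the first assertion.

Let $\sigma$ be local coordinates on $S$ centred at $s$. Let $H_{i,j}$ be the space of polynomials that are homogeneous of degree $i$ in $y$ and of degree $j$ in $\sigma$. In terms of Hamiltonians, the Lie algebra of $\Gamma_k$ is
\[
\bigoplus_{i\ge1,\ 2\le i+j\le k+1}H_{i,j},
\]
with the Poisson bracket in $y$, taken modulo functions of $\sigma$ and terms of degree $>k+1$. It is graded by $i+2j-2$. So $\Gamma_k=\SL_2\ltimes U$, where $U$ is unipotent and corresponds to the positive degrees. Before truncation we have $\{H_{3,0},H_{i,0}\}=H_{i+1,0}$ and $\{H_{1,1},H_{i+1,j}\}=H_{i,j+1}$. Therefore
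\[
U/[U,U]=H_{3,0}\oplus H_{1,1}=\mathrm{Sym}^3\C^2\oplus(\C^2\otimes T_s^*S).
\]

The identity component of a proper algebraic subgroup of $\SL_2$ fixes a line. Hence (A) implies that $G\to\SL_2$ is onto. Suppose that $G\cap U\neq U$. As $U$ is unipotent, the image of $G\cap U$ in $U/[U,U]$ is a proper $\SL_2$-submodule. It therefore vanishes in an irreducible quotient. This quotient is either $\mathrm{Sym}^3\C^2$, or the copy of $\C^2$ defined by a nonzero vector $\dot s\in T_sS$.

In the first case $G\cap U$ acts trivially on the affine space of values at the origin of connections on $\C^2$. In the second case it acts trivially on the affine space of tangent vectors to $\C^2\times S$ at $(0,s)$ that project to $\dot s$. In both cases $G$ acts on an affine space through the reductive group $\SL_2$, so it has a fixed point. This contradicts (B) or (C). Thus $G=\Gamma_k$.

A vector field with no nonconstant rational first integral has a Zariski dense trajectory through a general point \cite[Theorem~1.1]{Bonnet}. Consequently the pairs $(r,\exp(tX)\circ r)$ are Zariski dense in $R_k\times R_k$. An element of $\Vol(X)$ commutes with the flow, so its $k$-jet is determined algebraically by the $k$-jet of its restriction to a level set of $x$. If its source lies in $M_s$, the latter jet has the form $r'\circ r^{-1}$ with $r,r'\in R_k$. Hence $\Gal_k(X)$ contains all $k$-jets of $\Vol(X)$ with source in $M_s$. The $k$-jets of $\Vol(X)$ form a bundle with fibre $\Gamma_k$ over $M\times_SM$, so the second assertion follows.

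For the converse, note that preserving a rational connection, or the finite set of conjugates of an algebraic line field, is a Zariski closed condition on jets over a dense open subset of $M$. If the flow satisfies it, so does $\Gal(X)$. But the stabiliser of a point in $\Vol(X)$ acts transitively on the vertical directions and on the values of connections at that point.
\end{proof}

\section{Specialisation at infinity}\label{sec:infty}

Throughout this section we assume (H1) and (H2). Subtracting a constant from $V$, we take $c=0$. Put $\e=1/z$, $p=dq/dz$ and $L=\C(w,p,\e)$. Then
\[
X=-\e^2\partial_\e+p\,\partial_q-(\e p+V_q)\,\partial_p,\qquad \omega=\e^{-1}dq\wedge dp.
\]
All differentials are vertical, so $d\e=0$. Primes on $V_0$ and $V_1$ denote derivatives in $q$. At $\e=0$ the field reduces to $X_0=p\,\partial_q-V_0'\partial_p$, which has the first integral
\[
h=p^2/2+V_0.
\]
We write $C_h$ for the level curves of $h$ in the variables $(w,p)$, with $w\ne0$ if $w=e^q$.

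\subsection{The smooth levels and line fields}

For a loop $\ell$ in a smooth level $C_h$, avoiding $p=0$, put $I(h)=\int_\ell p\,dq$. Then
\[
I'=\int_\ell \frac{dq}{p},\qquad I''=-\int_\ell\frac{dq}{p^3}.
\]

\begin{lemma}\label{periods}
There is no algebraic function $r(h)$ such that $I''=(r'+r^2)I$ for all $\ell$. In particular $I''\neq0$ for some $\ell$.
\end{lemma}

\begin{proof}
By (H1), $dq/p$ is holomorphic on the smooth compactification $\overline C_h$. Suppose that $r$ exists. The equation has the solution $\exp\int r$, so the monodromy group of the space of functions $I$ is virtually solvable. The same is then true for the space of periods $I'$ of $dq/p$, which is a quotient of $H_1(\overline C_h,\C)$. By Deligne's theorem \cite[4.2.9]{Deligne}, the Zariski closure of the monodromy group of a smooth projective family has semisimple identity component. Hence the periods of $dq/p$ have finite monodromy. They have moderate growth, so they have convergent Puiseux expansions at $h=0$.

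By Riemann's bilinear relations, the area $\int_{\overline C_h}|dq/p|^2$ is a Hermitian form in these periods. It is therefore equivalent to a constant times a power of $h$ as $h\to0^+$. On the other hand, this area is a constant multiple of the integral of $|dq|^2/|h-V_0|$ over the $w$-sphere. The critical points of $V_0$ at level $0$ are nondegenerate and there is at least one, so this integral is comparable to $\log(1/h)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{noline}
The field $X$ satisfies {\rm(A)}.
\end{proposition}

\begin{proof}
The line spanned by $\partial_p$ is not invariant. The line spanned by $\partial_q+\rho\,\partial_p$ is invariant if and only if
\[
X\rho+\rho^2+\e\rho+V_{qq}=0.
\]
We have $X^2p+\e Xp+V_{qq}p=\e^2(p+V_{q\e})$. So the substitution $\rho=Xp/p+\e\psi/p^2$ turns the equation into
\begin{equation}\label{ric}
X_0\psi+\e\Big(X_1\psi+\frac{\psi^2}{p^2}+p^2+pV_{q\e}\Big)=0,
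\end{equation}
where $X=X_0+\e X_1$ and $X_1=-\e\partial_\e-(p+V_1'+O(\e))\partial_p$.

Suppose that $\psi\in\overline L$ is a solution. Expand it as a Puiseux series $\sum\psi_l\e^l$ with coefficients in $\overline{\C(w,p)}$, and let $\nu$ be its order. The constants of $X_0$ in this coefficient field are the algebraic functions of $h$. We shall also use the following fact. If $f\in\overline{\C(w,p)}$ and $X_0f$ is a rational function on the curve $C_h$ over $\overline{\C(h)}$, then all the periods of $(X_0f)\,dq/p$ vanish. Indeed, a normalised trace of $f$ is a rational primitive of this form.

If $\nu<-1$, the leading term of $\psi^2/p^2$ cannot cancel in \eqref{ric}.

If $\nu=-1$, then $X_0(1/\psi_{-1})=1/p^2$. If $-1<\nu<0$, the coefficients of $\e^\nu$ and $\e^{1+2\nu}$ give
\[
X_0\psi_\nu=0,\qquad X_0\psi_{1+2\nu}=-\psi_\nu^2/p^2.
\]
In both cases $I''=0$ for all $\ell$, contrary to Lemma~\ref{periods}.

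In the remaining case $\psi$ has no terms of negative order. Then $X_0\psi_0=0$, so $\psi_0$ is an algebraic function of $h$. The coefficient of $\e$ gives
\[
X_0\psi_1+(1-\psi_0'(h))(p^2+pV_1')+\psi_0^2/p^2=0.
\]
Multiplying by $dq/p$ and integrating over $\ell$, we get $(1-\psi_0')I=\psi_0^2I''$. If $\psi_0=0$, then $I=0$ for all $\ell$. Otherwise $I''=(r'+r^2)I$ with $r=1/\psi_0$. Both conclusions contradict Lemma~\ref{periods}.
\end{proof}

\subsection{The normal form at a node}

By (H2), the curve $C_0$ is singular and all its singular points are nodes. Let $(q,p)=(a,0)$ be one of them, and choose $\lambda$ with $\lambda^2=-V_0''(a)$. Put $\OO=\C[[q-a,p,\e]]$ and let $\FF\supset L$ be its field of fractions. By (H2), $X$ is a derivation of $\OO$. We need a Birkhoff normal form; see \cite{Bittmann} for a finer classification of such singularities.

\begin{lemma}\label{nf}
There are coordinates $(y_1,y_2,\e)$ on $\OO$ and a series $A\in\C[[n,\e]]$, where $n=y_1y_2$, such that $dy_1\wedge dy_2=dq\wedge dp$, $A(0)=\lambda$, and
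\[
Xy_1=(A-\tfrac\e2)y_1,\qquad Xy_2=(-A-\tfrac\e2)y_2,\qquad h\equiv\lambda n \mod (n^2,\e).
\]
\end{lemma}

\begin{proof}
In any coordinates with $dy_1\wedge dy_2=dq\wedge dp$, put $\Delta=-\e^2\partial_\e-\frac\e2(y_1\partial_{y_1}+y_2\partial_{y_2})$. The field $X-\Delta$ is vertical and divergence free, so it equals $X_H=H_{y_2}\partial_{y_1}-H_{y_1}\partial_{y_2}$ for some $H\in\OO$. The linear part of $X$ has eigenvalues $\lambda,-\lambda,0$. After a linear change fixing $\e$, we may assume that $H$ is $\lambda n$ plus terms of degree at least $3$.

Let $B$ be homogeneous of degree $l\geq3$ in $(y_1,y_2,\e)$. Since $\Delta$ raises degrees by one, conjugation by $\exp X_B$ changes $H$ by $\pm\lambda\{B,n\}$ and by terms of degree $>l$. We can thus remove, degree by degree, every monomial in which $y_1$ and $y_2$ have different exponents. Then $H\in\C[[n,\e]]$, and we take $A=\partial H/\partial n$. Finally $h\equiv H$ modulo $\e$, since both are Hamiltonians for $X_0$ vanishing at the origin.
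\end{proof}

Since $Xn=-\e n$ and $X\e=-\e^2$, the element
\[
\zeta=\lambda n/\e\in\FF
\]
is a first integral.

\begin{lemma}\label{const}
If $f\in\FF$ and $Xf\in\e\,\C(\zeta)$, then $f\in\C(\zeta)$.
\end{lemma}

\begin{proof}
Write $Xf=\e g(\zeta)$. The substitution $y_1=\e^{1/2}Y$, $y_2=\e^{1/2}\zeta/(\lambda Y)$ embeds $\FF$ in $\C(\zeta,Y)((\e^{1/2}))$. There $X=-\e^2\partial_\e+AY\partial_Y$, with $A\in\lambda+\e\,\C[\zeta][[\e]]$. Write $f=\sum f_l\e^l$, and suppose that the coefficients of index less than $l$ do not depend on $Y$. Then
\[
\lambda Y\partial_Yf_l=(l-1)f_{l-1}\quad(l\neq1),\qquad \lambda Y\partial_Yf_l=g\quad (l=1).
\]
The derivative of a rational function of $Y$ has no residue, so both sides vanish. By induction no $f_l$ depends on $Y$, and $f_l=0$ for $l\neq0$.
\end{proof}

Let $A_l$ be the homogeneous part of degree $l$ of $A$ in $(n,\e)$. We have $X(A_l/\e)=(1-l)A_l$. Let $b$ be the branch $y_2=\e=0$ of $C_0$, and put
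\[
\Theta=\frac1\e\sum_{l\ge2}\frac{A_l}{l-1}\in\FF,\qquad \eta_b=\frac1\lambda\Big(\frac{dy_1}{y_1}+d\Theta\Big).
\]
The form $\eta_b$ is closed and, for some $\kappa\in\C$,
\begin{equation}\label{coframe}
\omega=\eta_b\wedge d\zeta,\qquad \Lie_Xd\zeta=0,\qquad \Lie_X\eta_b=\lambda^{-1}dA_1=\kappa\e\,d\zeta.
\end{equation}
For the opposite branch $b^*$ we replace $(y_1,y_2,\lambda,A)$ by $(y_2,-y_1,-\lambda,-A)$. This leaves $\zeta$ unchanged and gives
\begin{equation}\label{jump}
\eta_b=\eta_{b^*}+r_b\frac{d\zeta}{\zeta},\qquad\text{where}\quad r_b=\frac1\lambda=\operatorname{Res}_b\frac{dq}{p}.
\end{equation}
We fix one normal form at each node of $C_0$.

\subsection{The singular level and connections}

Suppose now that $\nabla$ is an invariant connection defined over $L$. Its curvature is $\omega$ times an invariant traceless endomorphism. If that endomorphism were nonzero, one of its eigenspaces would contradict Proposition~\ref{noline}. So $\nabla$ is flat.

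At a node, let $\nabla(\eta_b,d\zeta)$ be the connection over $\FF$ for which $\eta_b$ and $d\zeta$ are parallel. It is invariant by \eqref{coframe}, because $\e$ is constant on the fibres. Write
\begin{equation}\label{local}
\nabla=\nabla(\eta_b,d\zeta)+\sum_{k=0}^3f^b_k\,\eta_b^k\,d\zeta^{3-k},\qquad f_k^b\in\FF.
\end{equation}
Invariance means that $Xf^b_k=-(k+1)\kappa\e f^b_{k+1}$, with $f_4^b=0$. By Lemma~\ref{const} and descending induction, each $f_k^b$ is a rational function of $\zeta$.

To the branch $b$ we can therefore attach a flat rational connection on a model plane, with coordinates $(\tau,\zeta)$ and area form $d\tau\wedge d\zeta$:
\[
\nabla^b=\nabla(d\tau,d\zeta)+\sum_{k=0}^3f^b_k(\zeta)\,d\tau^k\,d\zeta^{3-k}.
\]
Put $N_r(\tau,\zeta)=(\tau+r\log\zeta,\zeta)$ and $T_m(\tau,\zeta)=(\tau,\zeta+m)$. By \eqref{jump},
\begin{equation}\label{node}
\nabla^{b^*}=N_{r_b}^*\nabla^b.
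\end{equation}
The next lemma is where the rationality of $\nabla$ is used.

\begin{lemma}\label{transport}
Let $b$ and $b'$ be branches at nodes of $C_0$ that belong to the same irreducible component $C$. Then $\nabla^b=T_m^*\nabla^{b'}$ for some $m\in\C$.
\end{lemma}

\begin{proof}
Use the vertical coordinates $(q,j)$, where $j=h/\e$. Let $p_0$ be the restriction of $p$ to $C$. The substitution
\[
p=p_0\,(1+2\e j/p_0^2)^{1/2}=p_0+\e j/p_0+\cdots
\]
embeds $L$ in $\C(C)(j)((\e))$. Along $b$, the function $p_0$ is a power series in $q-a$, and $\OO=\C[[q-a,\,p-p_0,\,\e]]$. The same substitution therefore maps $\OO$ to $\C((q-a))[j][[\e]]$. This map is injective, as one sees from the lowest homogeneous part in $(p-p_0,\e)$. So it embeds $\FF$ in $\C((q-a))(j)((\e))$. The two embeddings are compatible with expansion along $b$, and they commute with $\partial_q$ and $\partial_j$.

If a series has no negative powers of $\e$, we call its constant term its \emph{limit}. The limit of an element of $\OO$ is its restriction to $b$. In particular $y_2$, $n$ and $\Theta$ are $O(\e)$. On $b$ we have $X_0y_1=\lambda y_1$, so $\eta_b$ has limit $dq/p_0$.

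By Lemma~\ref{nf}, $\zeta-j$ belongs to $\OO+(n^2/\e)\OO$. Hence $\zeta$ has limit $j+g_b$ for some $g_b\in\C[[q-a]]$. Now
\[
Xj=h-p^2-p\,(V_q-V_0')/\e
\]
has limit $-p_0^2-p_0V_1'$. Taking the limit in $X\zeta=0$, we obtain
\[
dg_b=\xi,\qquad\text{where}\quad\xi=p_0\,dq+dV_1.
\]
The form $\xi$ is rational on $C$ and does not depend on $b$. In particular $g_b$ converges.

The limit $(dq/p_0,\,dj+\xi)$ of the coframe $(\eta_b,d\zeta)$ is again a coframe, and the limit of $\zeta$ is not constant. So by \eqref{local} the Christoffel symbols of $\nabla$ in the coordinates $(q,j)$ have limits, namely the Christoffel symbols of
\[
\nabla\Big(\frac{dq}{p_0},\,dj+\xi\Big)+\sum_{k=0}^3f_k^b(j+g_b)\Big(\frac{dq}{p_0}\Big)^k(dj+\xi)^{3-k}.
\]
But the Christoffel symbols of $\nabla$ lie in $L$. Their limits are thus elements of $\C(C)(j)$ that do not depend on $b$. The limit coframe does not depend on $b$ either. Hence, for each $k$, the functions $f_k^b(j+g_b)$ and $f_k^{b'}(j+g_{b'})$ are expansions of one and the same element of $\C(C)(j)$.

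Continue $g_b$ analytically along a path in $C$ from $b$ to $b'$ that avoids the poles of $\xi$. It becomes $g_{b'}-m$ for some constant $m$. Then $f_k^b(\zeta)=f_k^{b'}(\zeta+m)$ for all $k$.
\end{proof}

\begin{lemma}\label{loop}
For some branch $b$, the connection $\nabla^b$ is preserved by a map
\[
\Phi(\tau,\zeta)=\Big(\tau+\sum_ic_i\log(\zeta+m_i),\ \zeta+m\Big)\qquad\text{with}\quad\sum_ic_i\neq0.
\]
\end{lemma}

\begin{proof}
If $C_0$ is irreducible, take any $b$. Lemma~\ref{transport} and \eqref{node} give $\nabla^b=T_m^*N_{r_b}^*\nabla^b$, and $r_b\neq0$.

Otherwise $-2V_0=W^2$ for a polynomial or Laurent polynomial $W$, and $C_0$ has two components $p=\pm W$. They meet at the zeros of $W$, which are simple by (H2). By (H1), these zeros are the only poles of $dq/W$ on the $w$-sphere. The residues are nonzero and their sum is zero. Hence the first component has two branches $b_1,b_2$ with $r_{b_1}\neq r_{b_2}$. Apply \eqref{node} and Lemma~\ref{transport} alternately along the cycle $b_1,b_1^*,b_2^*,b_2,b_1$. This gives a map $\Phi$ with $\sum c_i=r_{b_1}-r_{b_2}$.
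\end{proof}

The last step is a count of poles, as in H\"older's theorem on the gamma function.

\begin{proposition}\label{noconn}
The field $X$ satisfies {\rm(B)}.
\end{proposition}

\begin{proof}
Suppose that $\nabla$ exists, and take $b$ and $\Phi$ as in Lemma~\ref{loop}. Write $f_k=f_k^b$ and $F=\sum c_i/(\zeta+m_i)$. Since $\Phi^*\nabla(d\tau,d\zeta)=\nabla(d\tau,d\zeta)+F'd\zeta^3$, we have
\begin{equation}\label{diff}
F'\,d\zeta^3+\sum_kf_k(\zeta+m)\,(d\tau+F\,d\zeta)^k\,d\zeta^{3-k}=\sum_kf_k(\zeta)\,d\tau^k\,d\zeta^{3-k}.
\end{equation}
For $f\in\C(\zeta)$ and $l\ge1$, let $\Sigma_l(f)$ be the sum, over all $\zeta_0\in\C$, of the coefficients of $(\zeta-\zeta_0)^{-l}$ in the partial fraction expansion of $f$. It is unchanged by translations of $\zeta$. Moreover $\Sigma_1(F)=-\Sigma_2(F')=\sum c_i\neq0$ and $\Sigma_1(F')=0$.

If $f_1=f_2=f_3=0$, then $f_0(\zeta)-f_0(\zeta+m)=F'$. Applying $\Sigma_2$ gives a contradiction.

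Otherwise, let $k\ge1$ be the largest index with $f_k\ne0$. From \eqref{diff} we get $f_k(\zeta+m)=f_k(\zeta)$ and
\[
f_{k-1}(\zeta)-f_{k-1}(\zeta+m)=
\begin{cases}kf_kF&\text{if }k\ge2,\\ f_1F+F'&\text{if }k=1.\end{cases}
\]
If $m\neq0$, then $f_k$ is a nonzero constant, and applying $\Sigma_1$ gives a contradiction.

If $m=0$, then $k=1$ and $f_1=-F'/F=\zeta^{-1}+O(\zeta^{-2})$ at infinity. Put $\varphi=f_1/3$. Then
\[
\nabla^b_{\partial_\tau}\partial_\tau=0,\qquad \nabla^b_{\partial_\tau}\partial_\zeta=\nabla^b_{\partial_\zeta}\partial_\tau=\varphi\,\partial_\tau,\qquad \nabla^b_{\partial_\zeta}\partial_\zeta=f_0\,\partial_\tau-\varphi\,\partial_\zeta.
\]
So $[\nabla^b_{\partial_\tau},\nabla^b_{\partial_\zeta}]\,\partial_\zeta=-(\varphi'+2\varphi^2)\,\partial_\tau$. But $\varphi'+2\varphi^2=-\frac19\zeta^{-2}+O(\zeta^{-3})$ is not zero, whereas $\nabla^b$ is flat.
\end{proof}

\begin{theorem}\label{crit}
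Under {\rm(H1)} and {\rm(H2)}, the vector field $X$ of \eqref{E} satisfies {\rm(A)} and {\rm(B)}, and $\Gal(X)=\Vol(X)$.
\end{theorem}

\begin{proof}
Combine Propositions~\ref{noline} and~\ref{noconn} with Proposition~\ref{max}. Condition (C) is empty, since $S$ is a point.
\end{proof}

\section{The Painlev\'e equations}\label{sec:painleve}

\subsection{Reduction to the form \eqref{E}}

The changes of variables below are classical \cite{Boutroux,GLS,Takasaki}. We write them out because (H2) must be checked for every value of the parameters. Put $D=x\,d/dx$.

\begin{lemma}\label{reduction}
Every non-exceptional equation $\Pa{I},\dots,\Pa{V}$ is transformed, by a change of variables as in Remark~\ref{change}, into an equation \eqref{E} satisfying {\rm(H1)} and {\rm(H2)}.
\end{lemma}

\begin{proof}
\emph{The equations $\Pa{I}$, $\Pa{II}$, $\Pa{IV}$.} If $y=x^{1/2}q$ and $z=x^b/b$, then
\[
y''=x^{2b-3/2}\Big(q_{zz}+\e q_z-\frac{\e^2q}{4b^2}\Big).
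\]
For $\Pa{I}$ and $\Pa{II}$ take $y=u$. For $\Pa{IV}$ put $u=y^2$, which gives $y''=\frac34y^5+2xy^3+(x^2-\alpha)y+\frac\beta2y^{-3}$. We obtain \eqref{E} with $w=q$ and
\[
\begin{array}{lll}
\Pa{I}:& b=\frac54,& -V=2q^3+q+\frac2{25}\e^2q^2,\\[4pt]
\Pa{II}:& b=\frac32,& -V=\frac12(q^4+q^2)+\frac{2\alpha}3\e q+\frac1{18}\e^2q^2,\\[4pt]
\Pa{IV}:& b=2,& -V=\frac18q^2(q^2+2)^2-\frac\alpha4\e q^2+\e^2\big(\frac{1}{32}q^2-\frac{\beta}{16}q^{-2}\big).
\end{array}
\]
In each case all the critical points of $V_0$ are nondegenerate. In the first two cases $V$ is a polynomial. In the third, take $c=4/27$. The critical points at this level are given by $q^2=-2/3$, and $V$ is regular there.

\emph{The equation $\Pa{III}$.} It reads
\begin{equation}\label{P3}
D^2\log u=\alpha xu+\gamma(xu)^2+\beta\,x/u+\delta\,(x/u)^2.
\end{equation}
Let $m=2$ if $\gamma\ne0$, and $m=1$ otherwise. Let $n=2$ if $\delta\neq0$, and $n=1$ otherwise. Put $k=\frac1m+\frac1n$, $x=z^k$, $u=z^{1/m-1/n}w$ and $w=e^q$. We obtain \eqref{E} with
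\[
-V=k^2\Big(\frac\gamma2w^2+\alpha\e^{m-1}w-\beta\e^{n-1}w^{-1}-\frac\delta2w^{-2}\Big).
\]
Outside (E1), $V_0=c_+w^m+c_-w^{-n}$ with $c_+c_-\neq0$. Its critical points are nondegenerate, and $V$ is regular for $w\neq0$.

\emph{The equation $\Pa{V}$.} Put $u=\coth^2(q/2)$ and $w=e^q$. Since $(du/dq)^2=u(u-1)^2$, the equation becomes
\begin{equation}\label{P5}
D^2q=-\frac{\partial}{\partial q}\Big(\frac\delta4x^2\sinh^2q+\gamma x\sinh^2\frac q2-\alpha u+\frac\beta u\Big).
\end{equation}
If $\delta\neq0$, this is \eqref{E} with $z=x$ and $V_0=\frac{\delta}{16}(w-w^{-1})^2$. Take $c=-\delta/4$. The critical points at this level are $w=\pm i$. They are nondegenerate, and $V$ is regular for $w\neq0,\pm1$.

If $\delta=0$ and $\gamma\neq0$, we use Gromak's reduction to $\Pa{III}$. Choose $a,b$ with $a^2=2\alpha$ and $b^2=-2\beta$. Put $P=u/(u-1)=\cosh^2(q/2)$, and define $Q$ by
\[
DP=P(P-1)Q+aP+b(P-1).
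\]
Then $dq\wedge d(Dq)=dP\wedge dQ$. Up to a function of $x$, the Hamiltonian of \eqref{P5} is $\frac12P(P-1)Q^2+(aP+b(P-1))Q+\gamma xP$. Hence
\[
DQ=-(P-\tfrac12)Q^2-(a+b)Q-\gamma x.
\]
This expresses $P$ rationally in $x$, $Q$ and $DQ$. Eliminating $P$ gives
\[
D^2\log Q=\frac{Q^2}4+\frac{b-a}2\,Q-\frac{\gamma(1+a+b)x}{Q}-\frac{\gamma^2x^2}{Q^2}.
\]
With $x=t^2$, the function $Q/t$ of $t$ satisfies $\Pa{III}\big(2(b-a),-4\gamma(1+a+b),1,-4\gamma^2\big)$. This equation is not exceptional, so it was treated above.
\end{proof}

\subsection{Computation of the Galois groupoid}

\begin{theorem}\label{main}
Let $P$ be a Painlev\'e equation with arbitrary complex parameters. If $P$ is not exceptional, then $\Gal(P)=\Vol(P)$. If $P$ is exceptional, then $\Gal(P)$ is finite dimensional.
\end{theorem}

\begin{proof}
The non-exceptional equations $\Pa{I},\dots,\Pa{V}$ satisfy (A) and (B), by Lemma~\ref{reduction}, Theorem~\ref{crit} and Remark~\ref{change}. Proposition~\ref{max} gives $\Gal(P)=\Vol(P)$.

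For $\Pa{VI}$ outside (E3), this equality is the theorem of Cantat and Loray \cite{CL}; it is quoted in this form in \cite[\S1]{BCD}. The equations (E3) are birationally equivalent to $\Pa{VI}(0,0,0,\frac12)$ by B\"acklund transformations. The Galois groupoid of that equation preserves a transverse affine structure and is finite dimensional \cite{Casale6}.

It remains to treat (E1) and (E2). In (E1) we may assume $\beta=\delta=0$, after replacing $u$ by $1/u$, and we put $f=1/(xu)$. In (E2) we put $f=\cosh q=(u+1)/(u-1)$. Equations \eqref{P3} and \eqref{P5} become autonomous in the time $\log x$. Conservation of energy takes the form
\[
(Df)^2=\mu^2f^2+2c_1f+c_0,
\]
where $\mu^2$ is a nonconstant rational first integral, $c_1\in\C$ and $c_0\in\C[\mu^2]$. The functions $W_\pm=Df\pm(\mu f+c_1/\mu)$ satisfy $DW_\pm=\pm\mu W_\pm$ and $W_+W_-\in\C(\mu)$. Choose the sign of $\mu$ so that $W=W_+$ is nonzero. Then $\C(x,\mu,W)$ is a finite extension of $\C(x,u,v)$, and in these coordinates the flow is
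\[
(x,\mu,W)\longmapsto\big(x+t,\ \mu,\ (1+t/x)^\mu\,W\big).
\]
Its jets of all orders are rational functions of $x$, $\mu$, $W$, $t$, $(1+t/x)^\mu$ and $\log(1+t/x)$. Hence $\dim\Gal_k(P)\le6$ for all $k$.
\end{proof}

\subsection{The parameters as variables}

It remains to check (C). For this, and only for this, we use three known facts about the spaces of initial conditions. For each normalised family, the root variables form an affine space $\mathcal A$, which is a finite cover of the parameter space. Let $B$ be the $x$-line with the fixed singular points removed.

\begin{enumerate}
\item[(O1)] There is a smooth family of surfaces $\mathcal M\to B\times\mathcal A$ such that each $\mathcal M_s$, $s\in\mathcal A$, is birational to the phase space of the corresponding equation. On $\mathcal M$ the field $X$ is regular and preserves a regular vertical area form $\omega$ \cite{Okamoto,Sakai}.
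\item[(O2)] For each fibre $U$, the intersection form on $H_2(U,\Q)$ is negative semidefinite, of affine root type. The periods $\chi_\ell=\int_\ell\omega$ of the classes $\ell\in H_2(U,\Q)$, continued to nearby fibres, are the $\Q$-linear combinations of the root variables, up to a fixed scalar. They span the space of affine functions on $\mathcal A$. A generator $\ell_0$ of the radical of the intersection form has constant nonzero period \cite{Sakai}.
\item[(O3)] For every $s\in\mathcal A$, each invariant irreducible hypersurface of $\mathcal M_s$ is a locus of Riccati solutions \cite{NO,OKSO,UW24,UW3,W5,W6}. Such a locus meets a general fibre in compact $(-2)$-curves \cite{ST}.
\end{enumerate}

\begin{theorem}\label{param}
Let $S$ be a smooth irreducible locally closed subvariety, of positive dimension, of the parameter space of a normalised family. Then the Painlev\'e vector field $X$ on $\C^3\times S$ satisfies {\rm(A), (B), (C)} at a general point of $S$, and $\Gal(X)=\Vol(X)$.
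\end{theorem}

\begin{proof}
A normalised family contains at most countably many exceptional equations. So (A) and (B) hold at a general $s\in S$, by Theorem~\ref{main} and Proposition~\ref{max}.

To prove (C), we may pass to a generically \'etale cover and assume $S\subset\mathcal A$. There are countably many functions $\chi_\ell$. Hence, for general $s$, any $\chi_\ell$ that vanishes at $s$ vanishes on $S$. Fix such an $s$, and let $Z$ be an invariant rational lift of $\dot s\in T_sS$ with $dx(Z)=0$.

Regard $Z$ as a rational section of $T\mathcal M|_{\mathcal M_s}$. Since $X$ is regular and $[X,Z]=0$, the polar divisor of $Z$ is invariant. By (O3), on a general fibre $U$ of $\mathcal M_s\to B$, the section $Z$ is regular outside a union $E$ of compact curves $E_1,\dots,E_n$. The vertical form $\Lie_Z\omega$ is well defined on $\mathcal M_s$ and invariant. By (A) it equals $c\,\omega$ for some $c\in\C$.

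Let $N\subset H_2(U,\Q)$ be the span of the classes of the $E_i$. Consider the exact sequence
\[
H_2(U\setminus E,\Q)\longrightarrow H_2(U,\Q)\longrightarrow H_2(U,U\setminus E;\Q)\simeq H^2(E,\Q).
\]
The second arrow is given by the intersection numbers with the $E_i$. So every $\ell\in N^\perp$ is represented by a cycle on which $Z$ is regular, and
\[
d\chi_\ell(\dot s)=\int_\ell\Lie_Z\omega=c\,\chi_\ell(s)\qquad(\ell\in N^\perp).
\]
Taking $\ell=\ell_0$ gives $c=0$. Thus $d\chi_\ell(\dot s)=0$ for all $\ell\in N^\perp$.

If $\ell\in N$, then $\chi_\ell(s)=0$, because a holomorphic $2$-form vanishes on a curve. By the choice of $s$, the function $\chi_\ell$ vanishes on $S$, so again $d\chi_\ell(\dot s)=0$. The intersection form is semidefinite, so $N+N^\perp=H_2(U,\Q)$. It follows from (O2) that $\dot s=0$. This proves (C), and Proposition~\ref{max} completes the proof.
\end{proof}

We end with a consequence for individual families of solutions. For the full family $\Pa{VI}$, compare \cite{BCD}.

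\begin{corollary}
Let $S$ be as in Theorem~\ref{param}, and let $s$ be a general point of $S$, with local coordinates $\sigma$. Let $u(x,\sigma)$ be a local holomorphic family of solutions. Suppose that $u(\cdot,s)$ and $u'(\cdot,s)$ are algebraically independent over $\C(x)$. Then so are all the functions $\partial_\sigma^\nu u(\cdot,s)$ and $\partial_\sigma^\nu u'(\cdot,s)$, for $\nu\in\mathbb N^{\dim S}$.
\end{corollary}

\begin{proof}
Restriction to $y=0$ maps $R_k$ onto the space of $k$-jets at $s$ of those sections of $M\to S$ on which $x$ is constant. The jets of $\sigma\mapsto(x,u(x,\sigma),u'(x,\sigma))$ form the image of a trajectory in $R_k$. That trajectory is Zariski dense by Proposition~\ref{max}.
\end{proof}

\end{document}
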